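\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\inn}{\operatorname{inn}}
\newcommand{\im}{\operatorname{im}}

\title[The section conjecture for the generic pointed curve]{The profinite Birman exact sequence and the section conjecture for the generic pointed curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the sections of the profinite Birman exact sequence over every finite index subgroup of the pure mapping class group of genus $g\geq 3$ with $n\geq 0$ marked points. Up to conjugacy, they are the $n$ sections given by the marked points. It follows that Grothendieck's section conjecture is true for the generic $n$-pointed curve of genus $g$, also over every finite \'etale cover of the moduli space. The obstruction for $n=0$ comes from a closed surface group of crosscap pushing maps.
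\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\geq 2$ with fundamental group $\pi$, and let $\M_{g,n}$ be its pure mapping class group with $n\geq 0$ marked points. We write $\M_g=\M_{g,0}$. The pull-back to $\M_{g,n}$ of the {\it Birman exact sequence}
\[
1\longrightarrow \pi \longrightarrow \M_{g,1}\longrightarrow \M_g\longrightarrow 1
\]
is the homotopy sequence of the universal curve, and each marked point gives a {\it tautological} section of it. For $g\geq 3$, the tautological sections are the only holomorphic sections of the universal curve, by Hubbard~\cite{Hubbard} and Earle--Kra~\cite{Earle-Kra}. Chen~\cite{Chen} classified the continuous sections over the full group $\M_{g,n}$. Chen--Salter~\cite{Chen-Salter}, completing a program of Mess, showed that for $n=0$ and $g\geq 4$ there is no section over any finite index subgroup.

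The problem becomes arithmetic when $\pi$ is replaced by its profinite completion. Let $\mathcal C$ be a smooth proper curve of genus at least two over a finitely generated field $F$ of characteristic zero. Grothendieck's {\it section conjecture} says that $\mathcal C(F)$ is in bijection with the conjugacy classes of sections of $\pi_1(\mathcal C)\to \operatorname{Gal}(\overline F/F)$ (see \cite{Stix}). Hain~\cite{Hain} studied the generic $n$-pointed curve of genus $g$. For $g\geq 5$ he proved the conjecture when $n=0$, and a variant for the $\ell$-adic unipotent completion of $\pi$ when $n\geq 1$. Li--Litt--Salter--Srinivasan~\cite{LLSS} proved the case $n=0$ for $g\geq 3$. Luo--Watanabe~\cite{Luo-Watanabe} proved profinite non-splitting for $g\geq 3$ over the finite index subgroups which contain the Johnson subgroup. As far as we know, two cases were left open: arbitrary finite index subgroups, and the conjecture itself when $n\geq 1$, that is, when the curve has rational points.

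In this paper, we settle both. For $g\geq 3$ and $n\geq 0$, every profinite section over a finite index subgroup of $\M_{g,n}$ is conjugate to a tautological one (Theorem~\ref{main-thm}). Hence the section conjecture holds for the generic curve over every finite \'etale cover of the moduli space (Theorem~\ref{arith-thm}). The discrete classification follows, including the case $g=3$ missing from \cite{Chen-Salter} (Remark~\ref{discrete}).

Our starting point is the idea on which Omori~\cite{Omori}, following Szepietowski~\cite{Szepietowski}, bases his presentation for the mapping class group of a non-orientable surface: a crosscap is a blown-up point, so crosscap pushing maps are the values of a homomorphism on a fundamental group. In the orientation double cover they give a closed surface group in the stabilizer of a non-separating curve. We review this group in Section~\ref{Preliminaries} and use it twice for $n=0$. The outline of that case (pass to a subsurface, then use the class of a diagonal) is that of \cite{Chen-Salter}, who use handle pushing maps. Their tool, the Nielsen--Thurston classification, is not available for profinite lifts, and we work with the homology of finite covers instead. For $n\geq 1$ we attach a coset to every simple loop. We compare these cosets, in the manner of Gervais~\cite{Gervais} and Omori, by a check on a finite generating set.

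\section{Preliminaries}\label{Preliminaries}

In this section $\Sigma=\Sigma_g$ with $g\geq 2$, and $\Pi$ is the profinite completion of $\pi$. We write $\inn(x)$ for conjugation by $x$. We regard $\M_{g,1}$ as a subgroup of $\Aut(\pi)\subset\Aut(\Pi)$, so that the point pushing map of $\gamma\in\pi$ is $\inn(\gamma)$. By Scott's theorem~\cite{Scott}, the closure $\overline A\subset\Pi$ of a finitely generated subgroup $A\subset\pi$ is the profinite completion of $A$, and $\overline A\cap\pi=A$.

The letter $\ell$ denotes a prime. The {\it $\ell$-part} of an element $b$ of a profinite group is $b_\ell=b^\varepsilon$, where $\varepsilon\in\widehat\Z$ is the unit element of the factor $\Z_\ell$. We call $b$ an {\it $\ell$-element} if $b=b_\ell$.

\subsection{Dehn twists and the homology of finite covers}

An open subgroup $K\subset\Pi$ corresponds to a finite cover $Y_K\to\Sigma$, and $K^{\rm ab}\otimes\Z_\ell=H_1(Y_K;\Z_\ell)$. For $b\in\Pi$, choose $e\geq 1$ with $b^e\in K$ and put
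\[
[b]_K=\tfrac1e[b^e]\in H_1(Y_K;\Q_\ell).
\]
These classes are compatible with covering maps, and $[b]_K=[b_\ell]_K$. Open characteristic subgroups are cofinal, and we call them {\it characteristic} for short. The same notation is used for other compact manifolds.

Let $c$ be a multicurve on $\Sigma$. Let $c_i$ be the components of its preimage in a finite cover $Y$, and let $k_i$ be the degree of $c_i$ over its image. The cover may be branched away from $c$. Define an endomorphism of $H_1(Y;\Q_\ell)$ by
\[
N_c(v)=\sum_i\frac{v\cdot c_i}{k_i}\,c_i .
\]
It is defined over $\Q$, where $v\cdot N_c(v)=\sum_i(v\cdot c_i)^2/k_i$. Therefore
\begin{equation}\label{kerim}
\ker N_c=\{v\mid v\cdot c_i=0\text{ for all }i\},\qquad \im N_c=\operatorname{span}\{c_i\}.
\end{equation}

Suppose that $c$ is a single curve missing the base point, and let $t_c$ be the Dehn twist along $c$. If all $k_i$ divide $a$, then $t_c^a$ lifts to a multitwist which acts on $H_1(Y)$ by $1+aN_c$. (This fixes our convention for the direction of twists.) We also need the version for paths. Let $K$ be characteristic and let $Y^0\subset Y_K$ be the fiber over the base point. Lifting loops gives a continuous map $\Pi\to H_1(Y_K,Y^0;\Z_\ell)$, $h\mapsto\{h\}$, with $\{hh'\}=\{h\}+h\{h'\}$. If $a\in\widehat\Z$ is divisible by $|\Pi/K|$, then $t_c^a$ acts trivially on $\Pi/K$, and
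\begin{equation}\label{PL}
\{t_c^a(h)\}=\{h\}+aN_c\{h\}.
\end{equation}
This is clear for $h\in\pi$ and $a\in\Z$, and follows in general by continuity.

\begin{lem}\label{power}
Let $\Theta=\inn(x_1)t_c^m$ with $x_1\in\Pi$, and let $K$ be characteristic. For every sufficiently divisible $e\geq 1$ we have $\Theta^e=\inn(x)t_c^{me}$ with $x\in K$. In particular, $\Theta^e$ acts on $H_1(Y_K;\Q_\ell)$ by $1+meN_c$.
\end{lem}

\begin{proof}
Let $e$ be a multiple of $|\Pi/K|$ and of the order of $x_1t_c^m$ in the finite group $(\Pi/K)\rtimes\langle t_c\rangle/\langle t_c^{|\Pi/K|}\rangle$.
\end{proof}

Criteria of the next kind are due to Nakamura~\cite{Nakamura} and Hoshi--Mochizuki~\cite{Hoshi-Mochizuki}. We include the proof.

\begin{lem}\label{criterion}
\begin{enumerate}
\item Let $W$ be a closed two-sided hypersurface in a closed connected manifold $M$, and let $b$ be an $\ell$-element of $\widehat{\pi_1(M)}$. Suppose that, for a cofinal family of $K$, the class $[b]_K$ has intersection number zero with every component of the preimage of $W$. Then $b$ is conjugate into the closure of the fundamental group of a component of $M-W$.
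\item Let $c$ be a simple closed curve on $\Sigma$ and let $b\in\Pi$ be an $\ell$-element. If $[b]_K\in\im N_c$ for every characteristic $K$, then $b$ is conjugate into $\overline{\langle c\rangle}$.
\end{enumerate}
\end{lem}

\begin{proof}
Both hypotheses descend along covering maps, so they hold for all open subgroups. Suppose that the conclusion fails. By compactness, it fails in the quotient by some open normal subgroup $K$. Put $K'=\langle b\rangle K$. Since $K'/K$ is a non-trivial cyclic $\ell$-group, there is $\chi:K'\to\Z/\ell$ with $\chi(b)=1$ which vanishes on every subgroup that does not map onto $K'/K$.

By the choice of $K$, in case (1) the character $\chi$ vanishes on all loops of the cover for $K'$ which miss the preimage of $W$. In case (2) it vanishes on all lifts of $c$. In both cases these loops span a direct summand of the first integral homology group; in case (1) it is the kernel of the map to the homology of the dual graph. By hypothesis, the class of $b$ lies in their $\Z_\ell$-span. Thus $\chi(b)=0$, a contradiction.
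\end{proof}

\begin{lem}\label{visible}
Let $b\in\Pi$. If $N_c[b]_K=0$ for all non-separating curves $c$, all characteristic $K$ and all primes $\ell$, then $b=1$. In particular:
\begin{enumerate}
\item $\Pi$ is torsion-free;
\item if $b$ is fixed by a subgroup of $\Aut(\Pi)$ whose image in $\Out(\Pi)$ contains a finite index subgroup of $\M_g$, then $b=1$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $b$ is an $\ell$-element. Take a pants decomposition consisting of non-separating curves. By \eqref{kerim} and Lemma~\ref{criterion}(1), we may assume that $b\in\overline{\pi_1(P)}$ for one of the pairs of pants $P$. As its three boundary curves are non-separating, $\Sigma-P$ is connected. So two disjoint arcs which cut $P$ into a disk extend to disjoint non-separating closed curves $d_1,d_2$, each meeting $P$ in one arc.

The map from $\Sigma$ to the dual graph of $d_1\cup d_2$ induces $\rho:\Pi\to\widehat F_2$, where $F_2$ is free of rank two, and $\rho$ is injective on $\overline{\pi_1(P)}$. If $b\neq 1$, then $\rho(b)$ lies in an open subgroup $K_0$ which has a character to $\Z/\ell$ not vanishing on $\rho(b)$. In the cover for $\rho^{-1}(K_0)$, the class of $b$ then has non-zero image in the homology of the dual graph. So it has non-zero intersection with a lift of $d_1$ or $d_2$, contrary to the hypothesis.

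For (1), a torsion element has $[b]_K=0$. For (2), apply Lemma~\ref{power}.
\end{proof}

\begin{lem}\label{cup}
Let $G$ be a group and let $\alpha_j,\beta_j\in H^1(G;\Z)$ satisfy $\sum_j\alpha_j\cup\beta_j=0$. For every group $G'$ and homomorphism $\lambda:G'\to\widehat G$, we have $\sum_j\lambda^*\alpha_j\cup\lambda^*\beta_j=0$ in $H^2(G';\Z_\ell)$.
\end{lem}

\begin{proof}
The hypothesis says that $\alpha_j,\beta_j$ are the off-center coordinates of a homomorphism from $G$ to an integral Heisenberg group. It extends to a homomorphism from $\widehat G$ to the Heisenberg group over $\Z_\ell$. Compose this with $\lambda$.
\end{proof}

\subsection{The profinite dual graph of a non-separating curve}\label{section_graph}

Let $c$ be an oriented non-separating curve, and put $A=\pi_1(\Sigma-c)$ and $C=\overline{\langle c\rangle}$. For characteristic $K$, let $\G_K$ be the oriented dual graph of the preimage of $c$ in $Y_K$. Its edges are the lifts $c_i$, and a vertex $w$ corresponds to a complementary component $Y_w$. The inverse limit $\T$ of the $\G_K$ is an oriented graph with vertex set $\Pi/\overline A$ and edge set $\Pi/C$. We use the same letter for a vertex of $\T$ and for its images. A {\it measure} $\mu$ is a family of functions $\mu_K$ from the edges of $\G_K$ to $\Z_\ell$ which is compatible with summation along the fibers of $\G_{K'}\to\G_K$.

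\begin{lem}\label{measure}
\begin{enumerate}
\item The graph $\T$ has no circuits.
\item Let $\mu$ be a measure and let $\mathcal V$ be a finite, possibly empty, set of vertices of $\T$. Suppose that for every $K$ the class $\sum_i\mu_K(c_i)c_i$ lies in the sum of the images of $H_1(Y_w;\Q_\ell)$ for $w\in\mathcal V$. Then $\mu_K$ vanishes on each edge of $\G_K$ which is not incident with $\mathcal V$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K'$ be the kernel of $K\to H_1(Y_K;\Z/\ell^j)$, where $j\geq 1$.

(1) A circuit embeds in some $\G_K$, and there it is a non-zero class modulo $\ell^j$ which comes from $\G_{K'}$. But $H_1(Y_{K'})$ maps onto $H_1(\G_{K'})$, and it maps to zero in $H_1(Y_K;\Z/\ell^j)$.

(2) Let $c_0$ be an edge of $\G_K$ not incident with $\mathcal V$, and let $\varphi$ be the sum of the edges of $\G_{K'}$ over $c_0$. Each $Y_w$ has positive genus. So every complementary component in $Y_{K'}$ covers its image in $Y_K$ with degree divisible by $\ell^{2j}$, while every lift of $c_0$ has degree dividing $\ell^j$. Hence the number of edges of $\varphi$ which enter, or leave, a given vertex is divisible by $\ell^j$.

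Thus $\varphi$ is a cycle modulo $\ell^j$ in the graph obtained from $\G_{K'}$ by deleting $\mathcal V$. It is congruent to an integral cycle of that graph. Represent the latter by a $1$-cycle in $Y_{K'}$ which misses the components belonging to $\mathcal V$, and intersect with $\sum_i\mu_{K'}(c_i)c_i$. We obtain $\mu_K(c_0)\equiv 0\pmod{\ell^j}$ for every $j$.
\end{proof}

The following consequence is well known.

\begin{lem}\label{malnormal}
If $z\in\Pi$ and $zCz^{-1}\cap C\neq 1$, then $z\in C$. The centralizer of every open subgroup of $\Pi$ is trivial.
\end{lem}

\begin{proof}
By abelianizing we get $zc^az^{-1}=c^a$ for some $a\neq 0$ in $\widehat\Z$. Choose $\ell$ for which the image of $a$ in $\Z_\ell$ is non-zero. Then the lifts of $c$ given by the edges $zC$ and $C$ are homologous in every $Y_K$. Apply Lemma~\ref{measure}(2) to the difference of the two point masses, with $\mathcal V=\emptyset$. For the second claim, use two non-separating simple loops with independent homology classes.
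\end{proof}

\subsection{Simple loops and Humphries' generators}

Let $n\geq 1$, let $x_1,\dots,x_n$ be the marked points, and put $U=\pi_1(\Sigma-\{x_2,\dots,x_n\},x_1)$. A {\it simple loop} will mean an element of $U$ represented by a non-separating simple closed curve. Two simple loops form a {\it pair} if they have representatives which meet only at $x_1$, transversely. Three simple loops form a {\it triple} if any two of them form a pair and their classes in $H_1(\Sigma;\Z)$ are linearly independent. The group $\M_{g,n}$ acts transitively on simple loops and on unordered pairs. The proof of the next lemma uses Putman's trick~\cite{Putman}.

\begin{lem}\label{connected}
\begin{enumerate}
\item If a function on simple loops takes equal values on the two members of every pair, then it is constant.
\item Let $g\geq 3$. If a function on unordered pairs takes equal values on the three pairs in every triple, then it is constant.
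\end{enumerate}
\end{lem}

\begin{proof}
Write $\Sigma$ as a double cover of the sphere branched at $P_0,\dots,P_{2g+1}$. Here $x_1$ lies over $P_0$, the points $P_1,\dots,P_{2g+1}$ lie in this order on a line, and $P_0$ is off the line. Let $y_k$ be the preimage of the segment $P_0P_k$. Any three of the $y_k$ form a triple, because the only relation among their classes modulo $2$ involves all of them.

Let $a_k$ be the preimage of the segment $P_kP_{k+1}$ for $1\leq k\leq 2g$, and let $a_0$ be a lift of a curve closely surrounding the segment $P_1P_4$. The twists along $a_0,\dots,a_{2g}$ generate $\M_{g,1}$ by the theorem of Humphries and Johnson (see \cite[Section~4.4]{Farb-Margalit}). For $k\geq 1$ the curve $a_k$ meets only $y_k$ and $y_{k+1}$, and $a_0$ meets only $y_1,\dots,y_4$.

Place $x_2,\dots,x_n$ off all these curves. The complement of $\bigcup y_k$ consists of two disks. So $\pi_1(\Sigma-\{x_1,\dots,x_{j-1}\},x_j)$ is generated by loops which miss the other marked points and meet at most two of the $y_k$. By the Birman exact sequences, the pushing maps along these loops and the above twists generate $\M_{g,n}$.

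Each of these generators fixes at least one $y_k$, and at least two if $g\geq 3$. Consider the equivalence relation on simple loops generated by pairs, and the one on pairs generated by triples. Both are invariant under $\M_{g,n}$. All $y_k$ are equivalent, and so are all $\{y_k,y_l\}$. The generators preserve the first of these two equivalence classes, and also the second if $g\geq 3$. The lemma follows by transitivity.
\end{proof}

\subsection{The surface group of crosscap pushing maps}\label{section_crosscap}

Let $g\geq 3$, and let $S$ be the closed oriented surface of genus $q=g-1\geq 2$. It has a fixed point free, orientation reversing involution $\tau$, and $N_g=S/\tau$ is non-orientable of genus $g$. Blowing up a point of $N_g$ gives $N_{g+1}$, with one new crosscap. The composition of the point pushing map and the blowup homomorphism is the {\it crosscap pushing homomorphism}
\[
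\psi:\pi_1(N_g)\longrightarrow\M(N_{g+1})
\]
to the mapping class group of $N_{g+1}$ (see \cite{Szepietowski} and \cite[Section~2.2]{Omori}). We restrict $\psi$ to $\pi_1(S)$ and lift it to the orientation double cover $\Sigma$ of $N_{g+1}$.

The resulting homomorphism $\pi_1(S)\to\M_g$ is the monodromy of the following bundle $E\to S$. To obtain the fiber over $b\in S$, replace $b$ and $\tau b$ by their circles of tangent directions, and glue these circles by $-d\tau$. The glued circle is a non-separating curve $c$, which covers the core of the crosscap. These circles form a subbundle $W\subset E$, isomorphic to the unit tangent bundle of $S$, and
\[
E-W=\{(b,y)\in S\times S\mid y\neq b,\ y\neq\tau b\}.
\]

Let $\mathcal S\subset\M_g$ be the stabilizer of the oriented curve $c$. Cutting along $c$ gives a central extension
\begin{equation}\label{cut}
1\longrightarrow\langle t_c\rangle\longrightarrow\mathcal S\longrightarrow\M_{q,2}\longrightarrow 1 .
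\end{equation}
The monodromy of $E$ takes values in $\mathcal S$, and it sends a loop $\gamma$ to an element over the braid $(\gamma,\tau\gamma)$. So it is injective. We denote its image by $\Lambda\cong\pi_1(S)$. Then $\pi_1(E)$ is the preimage of $\Lambda$ in $\Aut(\pi)$.

\begin{lem}\label{crosscap1}
Let $E'\to E$ be a connected finite cover. Regard $E'$ as a bundle with connected fiber $Y$ over the cover of $S$ belonging to a subgroup $\Lambda'\subset\Lambda$. If $v\in H_1(Y;\Q_\ell)$ satisfies $(f-1)v\in\im N_c$ for all $f\in\Lambda'$, then $N_c(v)=0$.
\end{lem}

\begin{proof}
After shrinking $\Lambda'$, we may assume that it preserves each lift $c_i$ of $c$ and each complementary component. Let $Y_w$ be a compact component adjacent to $c_i$, and let $E_w\to S'$ be the corresponding bundle with fiber $Y_w$. Since $\chi(Y_w)\neq 0$, the transfer of Becker--Gottlieb~\cite{Becker-Gottlieb} shows that $H_2(E_w;\Q)\to H_2(S';\Q)$ is onto. By the five-term exact sequence, the coinvariants $H_1(Y_w;\Q)_{\Lambda'}$ inject into $H_1(E_w;\Q)$.

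The curve $c_i$ is a fiber of a boundary component of $E_w$ which finitely covers $W$. This is a circle bundle with non-zero Euler number, so $c_i=0$ in $H_1(E_w;\Q)$. Hence $c_i=\sum_j(f_j-1)y_j$ with $f_j\in\Lambda'$ and $y_j\in H_1(Y_w;\Q)$. The classes $y_j$ are orthogonal to $\im N_c$, and therefore
\[
v\cdot c_i=\sum_j\bigl((f_j^{-1}-1)v\bigr)\cdot y_j=0. \qedhere
\]
\end{proof}

\begin{lem}\label{crosscap2}
Let $\Lambda'\subset\Lambda$ have finite index, and let $\lambda:\Lambda'\to\widehat{\pi_1(E-W)}$ be a homomorphism. Let $\lambda_1,\lambda_2:\Lambda'\to\widehat{\pi_1(S)}$ be its compositions with the two projections. Suppose that $\lambda_1$ is the inclusion, and that there are $u_1,u_2\in\Q_\ell$ with
\[
[\lambda_2(\gamma)]=u_1[\gamma]+u_2\tau_*[\gamma]\in H_1(S;\Q_\ell)\qquad(\gamma\in\Lambda').
\]
Then $u_1u_2\neq 0$.
\end{lem}

\begin{proof}
Let $\alpha_j,\beta_j$ be a symplectic basis of $H^1(S;\Z)$, and let $\langle\ ,\ \rangle$ be the cup product pairing. The diagonal of $S\times S$ is dual to
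\[
(\alpha_1\cup\beta_1)\times 1+1\times(\alpha_1\cup\beta_1)-\sum_j(\alpha_j\times\beta_j-\beta_j\times\alpha_j).
\]
This class and its pull-back by ${\rm id}\times\tau$ vanish on $E-W$. Apply Lemma~\ref{cup}, evaluate on the fundamental class of $\Lambda'$, and divide by $[\Lambda:\Lambda']$. We get
\[
1+\langle L\alpha_1,L\beta_1\rangle-\operatorname{tr}L=0
\]
for $L=u_1+u_2\tau^*$ and for $L=u_2+u_1\tau^*$. As $\tau^*$ is an involution which reverses the pairing, we have $\operatorname{tr}\tau^*=0$ and $\langle\tau^*\alpha,\beta\rangle=-\langle\alpha,\tau^*\beta\rangle$. The two equations become
\[
1+u_1^2-u_2^2=2qu_1,\qquad 1+u_2^2-u_1^2=2qu_2 .
\]
If $u_2=0$, then the second gives $u_1=\pm1$, and the first gives $q=\pm 1$. This is false. The case $u_1=0$ is symmetric.
\end{proof}

\section{Sections of the universal curve}\label{section-mainthm}

Let $\Gamma\subset\M_{g,n}$ be a subgroup. A {\it lift} on $\Gamma$ is a homomorphism $\sigma:\Gamma\to\Aut(\Pi)$ which induces the natural map $\Gamma\to\M_g\to\Out(\Pi)$. No continuity is assumed. Since $\Pi$ has trivial center, lifts are the same as sections of the extension of $\Gamma$ by $\Pi$. In particular, a section of the profinite completion of the Birman exact sequence over an open subgroup gives a lift on a finite index subgroup. Forgetting all marked points except $x_i$ gives the {\it tautological lift} $\sigma_i:\M_{g,n}\to\M_{g,1}\subset\Aut(\Pi)$, which is well defined up to conjugation by $\pi$.

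Our main results are the following two theorems.

\begin{thm}\label{main-thm}
Let $g\geq 3$ and $n\geq 0$, and let $\Gamma\subset\M_{g,n}$ be any subgroup of finite index. Every lift on $\Gamma$ is conjugate by an element of $\Pi$ to $\sigma_i|_\Gamma$ for exactly one $i\in\{1,\dots,n\}$. In particular, there is no lift when $n=0$.
\end{thm}

\begin{thm}\label{arith-thm}
Let $g\geq 3$ and $n\geq 0$, and let $k$ be a finitely generated field of characteristic zero. Let $M$ be a connected finite \'etale cover of the moduli stack of smooth $n$-pointed curves of genus $g$ over $k$. Let $F$ be its function field, and let $\mathcal C$ be the proper universal curve over $F$. Then the maps
\[
\{x_1,\dots,x_n\}\longrightarrow\mathcal C(F)\longrightarrow\{\text{sections of }\pi_1(\mathcal C)\to\operatorname{Gal}(\overline F/F)\}/\text{conjugacy}
\]
are bijections.
\end{thm}

The bound on $g$ is sharp. For $g=2$, the Weierstrass points and the images of the $x_i$ under the hyperelliptic involution give further sections on finite covers. We make no claim about extensions of $F$ which ramify over the moduli stack.

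\subsection{Restriction to a point pushing subgroup}\label{section_push}

In this subsection we allow $g\geq 2$. Let $n\geq 1$, and let $\sigma$ be a lift on a finite index subgroup $\Gamma\subset\M_{g,n}$. Let $U_i\subset\M_{g,n}$ be the normal subgroup of pushing maps of $x_i$. We fix $i$, write $U=U_i=\pi_1(\Sigma-\{x_j\mid j\neq i\},x_i)$, and let $p:U\to\pi$ be the natural map. There is a unique homomorphism $s:U\cap\Gamma\to\Pi$ with $\sigma(v)=\inn(s(v))$. It satisfies
\begin{equation}\label{equivariance}
s(fvf^{-1})=\sigma(f)(s(v))\qquad(f\in\Gamma,\ v\in U\cap\Gamma).
\end{equation}

For characteristic $K\subset\Pi$, choose a characteristic subgroup of finite index in $U$ which is contained in $s^{-1}(K)$. Let $X_K\to\Sigma$ be the corresponding closed cover, branched over the $x_j$ with $j\neq i$.

\begin{lem}\label{intertwine}
The homomorphism $s$ induces $s_*:H_1(X_K;\Q_\ell)\to H_1(Y_K;\Q_\ell)$, and $s_*N_c=N_cs_*$ for every simple closed curve $c$ missing the $x_j$ with $j\neq i$.
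\end{lem}

\begin{proof}
Let $\delta\in U$ be a loop around one of the $x_j$. It is supported in a disk, so its centralizer in $\M_{g,n}$ maps onto $\M_g$. If $\delta^k\in\Gamma$, then $s(\delta^k)=1$ by \eqref{equivariance} and Lemma~\ref{visible}(2). Thus $s_*$ is defined. Now move $c$ off $x_i$, and apply \eqref{equivariance} to a sufficiently divisible power $f=t_c^a$. It acts on $H_1(X_K)$ by $1+aN_c$, and $\sigma(f)$ acts on $H_1(Y_K)$ by $1+aN_c$ by Lemma~\ref{power}.
\end{proof}

\begin{lem}\label{scalar}
For every $\ell$ there is $u\in\Q_\ell$ such that $[s(v)]=u[p(v)]$ in $H_1(\Sigma;\Q_\ell)$ for all $v\in U\cap\Gamma$.
\end{lem}

\begin{proof}
Take $K=\Pi$ and $X=X_K$. Let $\gamma$ be a simple loop, and let $\gamma_j$ be a lift of $\gamma$ to $X$ of degree $k_j$. By \eqref{kerim} and Lemma~\ref{intertwine}, we have $s_*\gamma_j=u(\gamma_j)k_j[\gamma]$ for some $u(\gamma_j)\in\Q_\ell$.

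Let $\{\beta,\gamma\}$ be a pair and let $\beta'$ be a lift of $\beta$. The equation $s_*N_\gamma\beta'=N_\gamma s_*\beta'$ reads
\[
\sum_j|\beta'\cap\gamma_j|\,u(\gamma_j)=\Bigl(\sum_j|\beta'\cap\gamma_j|\Bigr)u(\beta').
\]
So $u(\beta')$ is a weighted average, with positive rational weights, of the values of $u$ on the lifts of $\gamma$ which meet $\beta'$. The same holds with $\beta$ and $\gamma$ exchanged. Compose $u$ with any $\Q$-linear map $\Q_\ell\to\Q$, and apply the maximum principle on the finite intersection graph of the lifts. It follows that $u$ takes equal values on lifts which meet.

By Lemma~\ref{connected}(1), the value of $u$ on the lift through the base point of $X$ is therefore the same for all simple loops. Conjugates of simple loops are simple loops, so $u$ is constant on all lifts. Now $s_*N_\gamma v=N_\gamma s_*v$ gives $(s_*v)\cdot\gamma=u\,(p_*v)\cdot\gamma$ for all $v\in H_1(X)$ and all simple loops $\gamma$. Hence $s_*=up_*$.
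\end{proof}

\subsection{Proof of Theorem~\ref{main-thm} for $n=0$}

Suppose that $\sigma$ is a lift on a finite index subgroup $\Gamma\subset\M_g$. We use the notation of Sections~\ref{section_graph} and \ref{section_crosscap}, and fix a prime $\ell$. Put $t=t_c$ and $H=\Gamma\cap\mathcal S$, and write $H\cap\langle t\rangle=\langle t^m\rangle$.

Let $\widetilde{\mathcal S}\subset\Aut(\pi)$ be the group of based mapping classes which preserve the oriented curve $c$ by isotopies fixing the base point. It is an extension of $\mathcal S$ by $A$, and $t$ is central in it. The group $\inn(\Pi)\widetilde{\mathcal S}$ contains $\sigma(H)$ and acts on the oriented graph $\T$. The stabilizer of the base vertex $w_0=\overline A$ is $\inn(\overline A)\widetilde{\mathcal S}$. Put $\Theta=\sigma(t^m)$. It commutes with $\sigma(H)$, and so does its $\ell$-part $\Theta_\ell$ in the profinite group $\Aut(\Pi)$.

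\medskip
\textbf{Step~(1).} {\it The automorphism $\Theta_\ell$ fixes a vertex of $\T$.}

Let $K$ be characteristic, and write $\Theta^e=\inn(x)t^{me}$ with $x\in K$ as in Lemma~\ref{power}. We first show that $N_c[x]=0$ in $H_1(Y_K;\Q_\ell)$.

Put $\Lambda'=\Lambda\cap\Gamma$. The group $\pi_1(E)\cap\inn(K)\sigma(\Lambda')$ maps onto $\Lambda'$ with kernel $\pi\cap K$. So it defines a finite cover of $E$ with fiber $Y_K$. For $f\in\Lambda'$, write $\sigma(f)=\inn(y)\widetilde f$ with $y\in K$ and $\widetilde f$ in this group. We have $\widetilde f\in\inn(h)\widetilde{\mathcal S}$ for some $h\in\pi$, and then
\[
\widetilde f\,t^{me}\widetilde f^{-1}=\inn(r)t^{me},\qquad r=h\,t^{me}(h)^{-1}.
\]
By \eqref{PL}, we have $r\in K$ and $[r]\in\im N_c$. Since $\sigma(f)$ commutes with $\Theta^e$,
\[
x=y\,\widetilde f(x)\,r\,t^{me}(y)^{-1}.
\]
In homology this gives $(1-\widetilde f)[x]=[r]-meN_c[y]\in\im N_c$. Thus $N_c[x]=0$ by Lemma~\ref{crosscap1}.

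Now consider the mapping torus of $t^m$, with the torus swept out by $c$ as a hypersurface. Its profinite fundamental group is $\Pi\rtimes\overline{\langle\theta\rangle}$, where $\theta$ acts by $t^m$. The automorphism $\Theta$ is conjugation by an element $b=x_1\theta$, and $b^e=x\theta^e$. In the cover for $K\rtimes\overline{\langle\theta^e\rangle}$, the intersection numbers of $b^e$ with the lifted tori are the numbers $[x]\cdot c_i=0$. These covers are cofinal. By Lemma~\ref{criterion}(1), $b_\ell$ is conjugate into $\overline A\times\overline{\langle\theta\rangle}$, which proves the claim.

\medskip
\textbf{Step~(2).} {\it The group $\sigma(H)$ fixes a vertex of $\T$.}

We show that any two vertices $w,w'$ fixed by $\Theta_\ell$ are joined by a path of length at most two. After a conjugation, $w=w_0$ and $\Theta_\ell=\inn(x)t^a$, where $x\in\overline A$ and $a$ is a non-zero element of $\Z_\ell$. If $w'=h\overline A$, then $x\,t^a(h)=hx'$ for some $x'\in\overline A$. As $t$ fixes $\overline A$ pointwise, we get $x^et^{ae}(h)=h(x')^e$ for all $e$. Take $e$ divisible by $|\Pi/K|$. Then \eqref{PL} gives
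\[
ae\,N_c\{h\}=h[(x')^e]-[x^e].
\]
The two terms on the right come from $Y_{w'}$ and $Y_w$.

The numbers $\mu_K(c_i)=\{h\}\cdot c_i$ define a measure, and $N_c\{h\}$ is a non-zero multiple of $\sum_i\mu_K(c_i)c_i$, since all $c_i$ have the same degree. By Lemma~\ref{measure}(2), $\mu_K$ is supported on the edges incident with $w$ or $w'$. On the other hand, $\mu_K$ is a $1$-chain of $\G_K$ with boundary $\pm(w'-w)$. So the closed stars of $w$ and $w'$ in $\G_K$ have a common vertex. By compactness the same is true in $\T$.

By Lemma~\ref{measure}(1), the vertices fixed by $\Theta_\ell$ thus form a non-empty bounded subset of a tree. The group $\sigma(H)$ preserves this subset and hence its center, which is a vertex or the midpoint of an edge. As the orientation of edges is preserved, $\sigma(H)$ fixes a vertex.

\medskip
\textbf{Step~(3).} {\it The contradiction.}

Conjugate $\sigma$ so that $\sigma(H)\subset\inn(\overline A)\widetilde{\mathcal S}$. Then $\sigma(H)$ acts on $\overline A=\widehat A$, and on its quotient $\widehat{\pi_1(S)}$ obtained by filling in the two ends of $\Sigma-c$. This gives a homomorphism $\overline\sigma:H\to\Aut(\widehat{\pi_1(S)})$. The automorphism $\overline\sigma(t^m)$ is conjugation by an element which is fixed by $\overline\sigma(H)$, so it is trivial by Lemma~\ref{visible}(2). By \eqref{cut}, $\overline\sigma$ descends to a lift on a finite index subgroup $\overline\Gamma\subset\M_{q,2}$.

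Let $P=U_1U_2\subset\M_{q,2}$ be the pure braid group of $S$, with its projections $p_1,p_2:P\to\pi_1(S)$. On $P\cap\overline\Gamma$ we have $\overline\sigma=\inn\circ\,\overline s$ for a homomorphism $\overline s$. Lemma~\ref{scalar} gives scalars $u_1$ and $u_2$ for $U_1$ and $U_2$. The subgroups $U_1\cap\overline\Gamma$ and $U_2\cap\overline\Gamma$ generate a subgroup of finite index in $P$. Therefore
\begin{equation}\label{two}
[\overline s(v)]=u_1[p_1(v)]+u_2[p_2(v)]\qquad(v\in P\cap\overline\Gamma).
\end{equation}

Since $q\geq 2$, we can push the two marked points along disjoint simple loops $\beta$ and $\gamma$ with independent homology classes. There are classes in $H^1(S;\Q)$ dual to $\beta$ and $\gamma$ with cup product zero. The two pushing maps commute. Applying Lemma~\ref{cup} to the restriction of $\overline s$ to a group $\Z^2$ generated by their powers, we get $u_1u_2=0$.

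Finally, $\pi_1(E-W)$ is the preimage of $\Lambda$ in $\widetilde{\mathcal S}$. The group $\inn(\overline A)\pi_1(E-W)$ maps naturally to $\widehat{\pi_1(E-W)}$, because $\overline A=\widehat A$ and $\overline A\cap\pi=A$. Composing with $\sigma$, we obtain $\lambda:\Lambda\cap\Gamma\to\widehat{\pi_1(E-W)}$. Here $\lambda_1$ is the inclusion and $\lambda_2(\gamma)=\overline s(\gamma,\tau\gamma)$. By \eqref{two} and Lemma~\ref{crosscap2}, we have $u_1u_2\neq 0$. This contradiction proves the case $n=0$. \qed

\subsection{Proof of Theorem~\ref{main-thm} for $n\geq 1$}

Let $\sigma$ be a lift on $\Gamma$. The kernel of $\M_{g,n}\to\M_g$ is the product of the normal subgroups $U_1,\dots,U_n$. So the groups $U_i\cap\Gamma$ generate a subgroup of finite index in this kernel. Suppose that $\sigma$ is trivial on all of them. Since $\Pi$ is torsion-free, $\sigma$ is then trivial on the intersection of $\Gamma$ with the kernel. It descends to a lift on a finite index subgroup of $\M_g$, contrary to the case $n=0$.

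Thus we can fix $i$ such that the homomorphism $s$ of Section~\ref{section_push} is non-trivial. For a simple loop $\gamma\in U$, we write $\gamma$ also for $p(\gamma)$, and put $C_\gamma=\overline{\langle\gamma\rangle}\subset\Pi$.

\medskip
\textbf{Step~(1).} {\it Every simple loop $\gamma$ determines a coset $L(\gamma)\in\Pi/C_\gamma$.}

Let $\gamma^k\in\Gamma$ with $k\geq 1$. By \eqref{kerim} and Lemma~\ref{intertwine}, we have $[s(\gamma^k)]_K\in\im N_\gamma$ for every characteristic $K$. By Lemma~\ref{criterion}(2) and Lemma~\ref{scalar}, there is $z\in\Pi$ with
\begin{equation}\label{line}
s(\gamma^k)_\ell=z\gamma^{uk}z^{-1},
\end{equation}
where $uk\in\Z_\ell$, and $u$ depends on $\ell$ but not on $\gamma$.

Suppose that $u=0$ for all $\ell$. Then $s$ kills all powers of simple loops that lie in $\Gamma$. So $N_cs_*=s_*N_c=0$ for all non-separating $c$, all $K$ and all $\ell$. By Lemma~\ref{visible}, $s$ is trivial, which we have excluded. Hence we can fix $\ell$ with $u\neq 0$.

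By Lemma~\ref{malnormal}, the coset $L(\gamma)=zC_\gamma$ is determined by \eqref{line} and is independent of $k$. It follows from the definition that
\begin{equation}\label{conjugate}
L(v\gamma v^{-1})=s(v)\,L(\gamma)\,p(v)^{-1}\qquad(v\in U\cap\Gamma).
\end{equation}

\medskip
\textbf{Step~(2).} {\it If $\{\beta,\gamma\}$ is a pair, then $L(\beta)\cap L(\gamma)$ is a single element.}

Since $C_\beta\cap C_\gamma=1$, it suffices to show that the cosets meet. Order the pair so that $\beta\cdot\gamma=1$, and choose $z\in L(\beta)$ and $h_0\in L(\gamma)$. Let $K$ be characteristic. For $h\in\Pi$, let $\beta^h$ and $\gamma^h$ be the lifts to $Y_K$ through the point $Kh$ of the fiber over the base point. All $\gamma^h$ have the same degree $k'$.

Let $\gamma_j$ be the lifts of $\gamma$ to $X_K$, of degrees $k_j$, and let $\beta_0,\gamma_0$ be the lifts through the base point. By \eqref{line}, the class $s_*\beta_0$ is a multiple of $\beta^z$, and $s_*\gamma_j=u(k_j/k')\gamma^{h_j}$ for some $h_j\in\Pi$. For $j=0$ we may take the element $h_0$ chosen above. Let $Z$ be the set of lifts of $\gamma$ to $Y_K$ which meet $\beta^z$. Then $s_*N_\gamma\beta_0=N_\gamma s_*\beta_0$ shows that
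\begin{equation}\label{span}
\sum_j(\beta_0\cdot\gamma_j)\,\gamma^{h_j}\in\operatorname{span}Z .
\end{equation}

The stabilizer of $\beta^z$ in the deck group is transitive on the points where $\beta^z$ meets the preimage of $\gamma$. So $\beta^z$ meets each member of $Z$ the same number $r$ of times. Let $\widetilde\beta$ be the full preimage of $\beta$ in $Y_K$. The class
\[
\frac1{k'}\widetilde\beta-\frac1r\beta^z
\]
has intersection number $0$ with the members of $Z$, and $1$ with all other lifts of $\gamma$. Intersect it with \eqref{span}. Since $\beta_0\cdot\gamma_j\geq 0$ for all $j$ and $\beta_0\cdot\gamma_0>0$, we find that $\gamma^{h_0}\in Z$. This means that $h_0\in KzC_\beta C_\gamma$. As $K$ is arbitrary and $C_\beta C_\gamma$ is compact, we have $h_0\in zC_\beta C_\gamma$. Thus the two cosets meet.

\medskip
\textbf{Step~(3).} {\it All the cosets $L(\gamma)$ have a common element.}

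Let $\gamma_1,\gamma_2,\gamma_3$ be a triple, and let $z_{jk}$ be the element of $L(\gamma_j)\cap L(\gamma_k)$. Then
\[
z_{12}^{-1}z_{13}\in C_{\gamma_1},\qquad z_{13}^{-1}z_{23}\in C_{\gamma_3},\qquad z_{23}^{-1}z_{12}\in C_{\gamma_2},
\]
and the product of these three elements is $1$. The three homology classes are independent, so all three elements are trivial. By Lemma~\ref{connected}(2), the element $z$ of $L(\beta)\cap L(\gamma)$ does not depend on the pair. Hence $L(\gamma)=zC_\gamma$ for every simple loop $\gamma$.

\medskip
\textbf{Step~(4).} {\it The lift $\sigma$ is conjugate to $\sigma_i$.}

Conjugate $\sigma$ so that $z=1$, and let $v\in U\cap\Gamma$. Then \eqref{conjugate} reads $p(v)C_\gamma p(v)^{-1}=s(v)C_\gamma p(v)^{-1}$. So $p(v)^{-1}s(v)$ lies in every $C_\gamma$, and $s(v)=p(v)$.

Thus $\sigma$ and $\sigma_i$ agree on the normal subgroup $U\cap\Gamma$ of $\Gamma$. For $f\in\Gamma$, the inner automorphism $\sigma(f)^{-1}\sigma_i(f)$ therefore fixes $p(U\cap\Gamma)$ pointwise. The closure of this group is open in $\Pi$, so $\sigma(f)=\sigma_i(f)$ by Lemma~\ref{malnormal}. The index $i$ is unique, because $\sigma_j$ is trivial on $U_i$ for $j\neq i$. \qed

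\begin{rem}\label{discrete}
If $\sigma$ takes values in $\Aut(\pi)$, then the conjugating element $z$ lies in $\pi$. Indeed, let $\{\beta,\gamma\}$ be a pair. Then $z\gamma^kz^{-1}\in\pi$ for some $k\geq 1$. Elements of $\pi$ which are conjugate in $\Pi$ are conjugate in $\pi$ by Stebe~\cite{Stebe}. So $z\in\pi C_\gamma$ by Lemma~\ref{malnormal}, and likewise $z\in\pi C_\beta$. Writing $z=h\gamma^a=h'\beta^{a'}$ with $h,h'\in\pi$ and abelianizing, we get $a\in\Z$. Hence, for $g\geq 3$, every continuous section of the universal curve over a connected finite cover of the moduli space is homotopic to a tautological section.
\end{rem}

\subsection{Proof of Theorem~\ref{arith-thm}}

Put $G_F=\operatorname{Gal}(\overline F/F)$, fix an embedding $\overline k\subset\mathbb C$, and identify the geometric fundamental group of $\mathcal C$ with $\Pi$. Sections correspond to continuous homomorphisms $\sigma:G_F\to\Aut(\Pi)$ which induce the outer Galois action. We write $\sigma_i$ for the one given by $x_i$. The second map of the theorem is injective for every such curve over a finitely generated field, by the Mordell--Weil theorem (see \cite{Stix}). So it suffices to show that each $\sigma$ is conjugate to some $\sigma_i$.

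Choose a connected finite \'etale Galois cover $M'\to M$ which is a scheme, with function field $F'$. We claim that $\sigma|_{G_{F'}}$ factors through $\pi_1(M')$. This is a standard weight argument. Let $D\subset G_{F'}$ be a decomposition group at a point of $M'$ of codimension one, and let $I\cong\widehat\Z(1)$ be its inertia group. The curve has good reduction at this point, so $\sigma(I)$ is topologically generated by $\inn(b)$ for some $b\in\Pi$.

Suppose that $b\neq 1$. Choose an open subgroup $K$ containing $b$, and a prime $\ell$, such that $b$ has non-zero image in $K^{\rm ab}\otimes\Z_\ell$. The stabilizer $D'$ of $K$ in $D$ is open and contains $I$. The group $K\rtimes D'$ defines a curve over a henselian field whose Jacobian has Tate module $K^{\rm ab}\otimes\Z_\ell$, and $I$ acts trivially on this module. By the criterion of N\'eron--Ogg--Shafarevich~\cite{Serre-Tate}, the Jacobian has good reduction. So $\sigma|_I$ gives a non-zero Galois equivariant map from $\Z_\ell(1)$ to the Tate module of an abelian variety over a finitely generated field. This is impossible. Indeed, at a closed point of a model with residue field of order $Q$ prime to $\ell$, Frobenius acts on $\Z_\ell(1)$ by $Q$, while its eigenvalues on the Tate module have absolute value $Q^{1/2}$ by Weil's theorem. Thus $\sigma(I)=1$, and the claim follows from the purity of the branch locus.

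The geometric fundamental group of $M'$ is the profinite completion of a finite index subgroup $\Gamma\subset\M_{g,n}$, and $\sigma$ restricts to a lift on $\Gamma$. By Theorem~\ref{main-thm} we have $n\geq 1$, and after a conjugation $\sigma=\sigma_i$ on $\Gamma$ for some $i$. By continuity, $\sigma=\sigma_i$ on the normal subgroup $G_0=\operatorname{Gal}(\overline F/F'\overline k)$ of $G_F$. For $f\in G_F$, the inner automorphism $\sigma(f)^{-1}\sigma_i(f)$ then centralizes $\sigma_i(G_0)$, which contains an open subgroup of $\inn(\Pi)$. By Lemma~\ref{malnormal} it is trivial. Hence $\sigma=\sigma_i$. \qed

\begin{thebibliography}{99}

\bibitem{Becker-Gottlieb}
J. C. Becker, D. H. Gottlieb, \emph{The transfer map and fiber bundles}, Topology \textbf{14} (1975), 1--12.

\bibitem{Chen}
L. Chen, \emph{The universal $n$-pointed surface bundle only has $n$ sections}, arXiv:1611.04624.

\bibitem{Chen-Salter}
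L. Chen, N. Salter, \emph{The Birman exact sequence does not virtually split}, arXiv:1804.11235.

\bibitem{Earle-Kra}
C. J. Earle, I. Kra, \emph{On sections of some holomorphic families of closed Riemann surfaces}, Acta Math. \textbf{137} (1976), 49--79.

\bibitem{Farb-Margalit}
B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton Math. Ser. \textbf{49} (2012).

\bibitem{Gervais}
S. Gervais, \emph{Presentation and central extensions of mapping class groups}, Trans. Amer. Math. Soc. \textbf{348} (1996), 3097--3132.

\bibitem{Hain}
R. Hain, \emph{Rational points of universal curves}, J. Amer. Math. Soc. \textbf{24} (2011), 709--769.

\bibitem{Hoshi-Mochizuki}
Y. Hoshi, S. Mochizuki, \emph{On the combinatorial anabelian geometry of nodally nondegenerate outer representations}, Hiroshima Math. J. \textbf{41} (2011), 275--342.

\bibitem{Hubbard}
J. H. Hubbard, \emph{Sur les sections analytiques de la courbe universelle de Teichm\"uller}, Mem. Amer. Math. Soc. \textbf{166} (1976).

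\bibitem{LLSS}
W. Li, D. Litt, N. Salter, P. Srinivasan, \emph{Surface bundles and the section conjecture}, arXiv:2010.07331.

\bibitem{Luo-Watanabe}
M. Luo, T. Watanabe, \emph{On the Birman exact sequence of the subgroups of the mapping class group of genus three}, preprint.

\bibitem{Nakamura}
H. Nakamura, \emph{Galois rigidity of pure sphere braid groups and profinite calculus}, J. Math. Sci. Univ. Tokyo \textbf{1} (1994), 71--136.

\bibitem{Omori}
G. Omori, \emph{An infinite presentation for the mapping class group of a non-orientable surface}, arXiv:1601.01416.

\bibitem{Putman}
A. Putman, \emph{A note on the connectivity of certain complexes associated to surfaces}, Enseign. Math. \textbf{54} (2008), 287--301.

\bibitem{Scott}
P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. \textbf{17} (1978), 555--565.

\bibitem{Serre-Tate}
J.-P. Serre, J. Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. \textbf{88} (1968), 492--517.

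\bibitem{Stebe}
P. F. Stebe, \emph{Conjugacy separability of certain Fuchsian groups}, Trans. Amer. Math. Soc. \textbf{163} (1972), 173--188.

\bibitem{Stix}
J. Stix, \emph{Rational points and arithmetic of fundamental groups}, Lecture Notes in Math. \textbf{2054} (2013).

\bibitem{Szepietowski}
B. Szepietowski, \emph{Crosscap slides and the level 2 mapping class group of a nonorientable surface}, Geom. Dedicata \textbf{160} (2012), 169--183.

\end{thebibliography}
\end{document}
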